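\documentclass[envcountsame,envcountsect]{llncs}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\CWP}{\mathrm{CWP}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Bg}{\mathrm{Big}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dU}{\mathfrak{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tL}{\widetilde{\Lambda}}

\begin{document}
\title{Compressed word problems in hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Let $G$ be a relatively hierarchically hyperbolic group whose domains are
realized by subgroups that commute when the domains are orthogonal, in the
way mapping classes with disjoint supports do. We prove that the compressed
word problem for $G$ is polynomial time Turing-reducible to the compressed
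word problems for the groups of the minimal domains. This gives
deterministic polynomial time algorithms for Artin groups of large and
hyperbolic type, extensions of lattice Veech groups, graph manifold groups,
mapping class groups and braid groups.
\end{abstract}

\section{Introduction}

The \emph{compressed word problem} $\CWP(G)$ of a finitely generated group
$G$ asks whether the word produced by a given \emph{straight-line program}
(SLP) is trivial in $G$. This word can be exponentially longer than the
program. A polynomial time algorithm for $\CWP(G)$ yields one for the
ordinary word problem of each finitely generated subgroup of $\Aut(G)$
\cite{Schl,LS}. See \cite{Lbook} for an account of the subject.

Polynomial time algorithms are known for free groups \cite{Loh}, virtually
special groups \cite{Lbook}, hyperbolic groups \cite{HLS}, and groups
hyperbolic relative to free abelian subgroups \cite{HR}. There are transfer
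theorems for free products \cite{LS} and graph products \cite{HLM}. Our
starting point is the transfer theorem of Haubold and Lohrey \cite{HL} for
HNN-extensions and amalgamated products over finite subgroups. On the other
hand, the problem is $\mathsf{PSPACE}$-complete for Thompson's group $F$ and
the Grigorchuk group \cite{BFLW}.

These positive results use hyperbolicity or commutation.
\emph{Hierarchically hyperbolic groups} (HHGs), introduced by Behrstock,
Hagen and Sisto \cite{BHS1,BHS2} after work of Masur and Minsky
\cite{MM1,MM2}, combine the two. An element of such a group has coordinates in
a family of hyperbolic spaces indexed by \emph{domains}. In a mapping class
group the domains are subsurfaces and the spaces are their curve graphs. In a
\emph{relative} HHG the spaces of minimal domains may be arbitrary. We
consider relative HHGs \emph{with supports}
(Definition~\ref{D supports}). Each domain $U$ then carries a subgroup $G_U$,
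which plays the role of the mapping classes supported in $U$. Certain minimal
domains, including all non-hyperbolic ones, are called \emph{atoms}. Our main
result (Theorem~\ref{T main}) is
\[
\CWP(G)\ \le_T^P\ \{\CWP(G_V)\mid V\text{ is an atom}\}.
\]
For an HNN-extension over finite subgroups, the atoms are the cosets of the
base group, and we recover the transfer theorem of \cite{HL} for a fixed
extension. If all atoms have cyclic groups, then $\CWP(G)\in\mathsf P$. This
applies to the groups listed in the abstract, and in particular to all Artin
groups of extra-large type. For braid groups the question is raised in
\cite{Lbook}; linearity gives only a randomized algorithm. We do not treat
HHGs without supports, nor $\Aut(F_n)$; see Section~\ref{S open}.

As in \cite{Loh,HL,HLS}, we process the SLP bottom-up and keep a reduced word
for each variable. In \cite{HL,HLS}, two parallel reduced words are connected
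by elements of a fixed finite set. Here the hyperbolic spaces are not locally
finite, and the connecting elements are themselves compressed. We therefore
argue by induction on the level of a domain $U$, and write an element of
$G_U$ as a compressed quasi-geodesic whose letters are compressed elements of
lower level.

The proof has two parts. The first part
(Sections~\ref{S reduced}--\ref{S bounded}) deals with words of boundedly many
letters. Such a word can be shortened and tested for triviality with a
\emph{bounded} number of lower level operations. The algorithm is an
exhaustive search, and we bound its depth by an argument in an ultrapower of
$G$. A difficulty is that the amount of twisting along the boundary of $U$ is
given by a quasimorphism on $G_U$, which we cannot assume to be computable. We
show that this coordinate is never needed. The second part
(Sections~\ref{S cancel} and~\ref{S finish}) deals with exponentially long
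cancellations. From the two given SLPs we construct a transducer that maps
parallel paths to \emph{equal} strings. It is a version, adapted to the input,
of the canonical cylinders of Rips and Sela \cite{RS}. Plandowski's algorithm
\cite{Pla} then finds the end of the cancellation.

\section{Preliminaries}

The length of a word $w$ is $\len(w)$, its prefix of length $i$ is $w[:i]$,
and $w[i:j]$ is the factor from position $i$ to position $j$. Polynomial time
Turing-reducibility is written $\le_T^P$.

\subsection{Straight-line programs}\label{S SLP}

An SLP is an acyclic context-free grammar with one production per variable.
A \emph{composition system} may also use factors $B[i:j]$ of variables in its
right-hand sides. The following can be done in polynomial time; see also
\cite{Lbook}.
\begin{itemize}
\item Convert a composition system into an SLP \cite{Hag}.
\item Compute the length, or a specified letter, of a compressed word.
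\item Compute the longest common prefix of two compressed words, by \cite{Pla}
and binary search.
\item Compute an SLP for the image of a compressed word under a given
deterministic finite state transducer, and the state reached \cite{BCR}.
\end{itemize}
A word with an SLP of size $s$ has $O(ks)$ distinct factors of length $k$,
because each factor of length at least two crosses a boundary in some
right-hand side. They can be listed in time polynomial in $k$ and $s$.

\subsection{Hyperbolic spaces}\label{S hyp}

We write $(x|y)_z$ for the Gromov product. A path is a
\emph{$\kappa$-quasi-geodesic} if each subpath whose endpoints have distance
$d$ has length at most $\kappa d+\kappa$. In a $\delta$-hyperbolic graph we
use the Morse lemma and the following standard facts \cite{GH}.
\begin{itemize}
\item $(x_0|x_k)_z\ge\min_i(x_{i-1}|x_i)_z-\delta\lceil\log_2k\rceil$.
\item For each $C$ there are $k,\kappa$ such that a path is a
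$\kappa$-quasi-geodesic if its subpaths of length at most $k$ are
$C$-quasi-geodesics.
\item For all $\kappa,c$ there are $\ell_0,\lambda$ with the following
property. A concatenation of $\kappa$-quasi-geodesics is a
$\lambda$-quasi-geodesic if consecutive pieces have Gromov product at most $c$
at their common point, and all pieces but the first and last have length at
least $\ell_0$.
\end{itemize}
An action is \emph{acylindrical} if for each $b$ there are $R,N$ such that,
for any two points at distance at least $R$, at most $N$ group elements move
both points by at most $b$.

\subsection{Hierarchically hyperbolic groups}

Let $G$ be a relative HHG \cite{BHS2}. We list the properties that we use. We
keep only the set $\dU$ of those domains to which $G$ has unbounded
projection, and we assume that the maximal domain $S$ lies in $\dU$.

Two domains are \emph{nested} ($V\sqsubseteq W$, a partial order),
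\emph{orthogonal} ($V\perp W$) or \emph{transverse} ($V\pitchfork W$). If
$V\sqsubseteq W$ and $W\perp W'$, then $V\perp W'$. Chains and pairwise
orthogonal families have bounded size. The group acts on $\dU$ with finitely
many orbits. Each domain $V$ has a geodesic space $\cC V$, and there are
uniformly coarsely Lipschitz projections $G\to\cC V$. We write $d_V(x,y)$ for
the distance between projections. The spaces are uniformly hyperbolic, except
possibly for minimal domains. If $V\pitchfork W$ or $V\sqsubsetneq W$, then a
coarse point $\rho^V_W\in\cC W$ is \emph{defined}. All these data are
equivariant, and there is a constant $E$ such that the following hold.
\begin{enumerate}[(H1)]
\item If $V\pitchfork W$, then $\min\{d_V(x,\rho^W_V),d_W(x,\rho^V_W)\}\le E$
for all $x\in G$.
\item If $V\sqsubsetneq W$ and $d_V(x,y)>E$, then each geodesic in $\cC W$
between the projections of $x$ and $y$ passes within $E$ of $\rho^V_W$.
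\item If $V,V'$ are nested or orthogonal and $\rho^V_W,\rho^{V'}_W$ are both
defined, then these points have distance at most $E$ (see
\cite[Lemma~1.5]{DHS} for the orthogonal case).
\item For each $K$, only finitely many $g\in G$ have $d_V(1,g)\le K$ for all
$V$.
\item Any two elements are joined by a \emph{hierarchy path}. This is a uniform
quasi-geodesic in $G$ that projects to a uniform unparametrized quasi-geodesic
in each $\cC V$.
\end{enumerate}

\subsection{Supports}\label{S supports}

Suppose that the following additional data are given equivariantly:
\begin{itemize}
\item a set of minimal elements of $\dU$, called \emph{atoms}, which includes
all domains with a non-hyperbolic space;
\item for each $U\in\dU$ a finitely generated group $G_U\le\Stab(U)$, with
$G_S=G$;
\item for each $U\in\dU$ a finite set $\partial U$ of atoms orthogonal to $U$,
which is empty if $U$ is an atom.
\end{itemize}
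Put $\Sigma_U=\{V\in\dU\mid V\sqsubseteq U\}\cup\partial U$. A \emph{system} is
a set $\Sigma=\Sigma_{U_1}\cup\dots\cup\Sigma_{U_k}$, $k\ge0$, whose
\emph{generators} $U_i$ are pairwise orthogonal. We put
$G_\Sigma=\langle G_{U_1},\dots,G_{U_k}\rangle$. Let $W^\perp$ consist of the
domains orthogonal to $W$, together with $W$ itself if $W$ lies in some
$\partial U$.

\begin{definition}\label{D supports}
$G$ is a \emph{relative HHG with supports} if the following hold.
\begin{enumerate}[(S1)]
\item If $V\in\Sigma_U$, then $G_V\le G_U$ and $\Sigma_V\subseteq\Sigma_U$. If
$U\perp V$, then $G_U$ fixes $V$ and commutes with $G_V$.
\item For each $U$ there is $K$ such that $d_V(1,q)\le K$ for all $q\in G_U$
and $V\notin\Sigma_U$, and such that for each $y\in G$ some $q\in G_U$ has
$d_V(q,y)\le K$ for all $V\in\Sigma_U$.
\item Each $W^\perp$ is a system. The intersection of two systems is a system.
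\item For each $K$, only finitely many $U$ satisfy $d_W(1,\rho^U_W)\le K$
whenever $\rho^U_W$ is defined. The image of $\Stab(U)$ in $\Out(G_U)$ is
finite.
\item If $U$ is not an atom, then $\Sigma_U\setminus\{U\}$ has a finite set
$\cV_U$ of representatives of $G_U$-orbits. Let $Z_U$ be the central subgroup
of $G_U$ generated by the $G_L$, $L\in\partial U$. Let $X_U$ be the Cayley
graph of $G_U/Z_U$ with respect to a finite generating set together with the
groups $G_V$, $V\in\cV_U$. Then the projection induces a quasi-isometry
$X_U\to\cC U$, and $G_U/Z_U$ acts acylindrically on $X_U$.
\end{enumerate}
\end{definition}

For a mapping class group, the atoms are the annuli and $\partial U$ consists
of the boundary annuli of $U$. Commutation hypotheses of a similar kind appear
in \cite{AB,CHK}.

We note some consequences. The system $V^\perp$ contains $\partial W$ if it
contains $W$. So
\begin{equation}\label{E protect}
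V\perp W\text{ and }L\in\partial W\quad\text{imply}\quad V\perp L\text{ or }V=L .
\end{equation}
Hence each domain of a system is nested in or orthogonal to each generator.
Also, the boundary atoms of the generators are pairwise orthogonal, so they
form a system. Applying (S2) to the generators one after the other shows that
(S2) holds for $\Sigma$ and $G_\Sigma$. Moreover, for a constant $K_\Sigma$,
\begin{equation}\label{E rho}
d_W(1,\rho^V_W)\le K_\Sigma\quad\text{if }V\in\Sigma,\ W\notin\Sigma
\text{ and }V\not\perp W.
\end{equation}
Indeed, $W$ is not nested in $V$, and $G_\Sigma$ has unbounded projection to
$\cC V$ and bounded projection to $\cC W$. So (H1) or (H2) applies.

Atoms have \emph{level} $0$. Any other domain $U$ has the least positive level
that exceeds the levels in $\Sigma_U\setminus\{U\}$. Levels are bounded. Let
$N$ bound the size of orthogonal families, and give a system the weight
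$\sum_M(N+1)^{\mathrm{level}(M)}$, where $M$ runs over its maximal domains.
These are pairwise orthogonal, so a smaller system has smaller weight. Thus
\emph{chains of systems have bounded length}.

\subsection{Ultrapowers}\label{S ultra}

A star denotes the ultrapower with respect to a given ultrafilter. Elements of
$G\le G^*$ are \emph{standard}. A system always means a system in $\dU$. An
ultraproduct of systems is an \emph{internal system}. For $V\in\dU^*$ we write
$x\sim_Vy$ if $d_V(x,y)$ is finite, and we put
\[
\Bg(x,y)=\{V\in\dU^*\mid x\not\sim_Vy\},\qquad \Bg(y)=\Bg(1,y).
\]
The supremum of the $d_V(1,y)$ is attained up to an error of $1$. So (H4), (S2)
and (S4) give the following.
\begin{enumerate}[(U1)]
\item $\Bg(y)\subseteq\Sigma^*$ if and only if $y\in G_\Sigma^*\,G$. In
particular, $\Bg(y)=\emptyset$ if and only if $y$ is standard.
\item Let $\Gamma$ be an internal system and $u\in G^*$. Suppose that
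$u\sim_W\rho^M_W$ whenever $M$ is a generator of $\Gamma$ and $\rho^M_W$ is
defined. Then $\Gamma=u\Sigma^*$ for a system $\Sigma$.
\end{enumerate}

\section{Compressed word problem of a relative HHG with supports}

For this section we fix a relative HHG $G$ with supports. All constants may
depend on it. Up to conjugacy there are only finitely many groups $G_V$.

\begin{theorem}\label{T main}
$\CWP(G)\le_T^P\{\CWP(G_V)\mid V\text{ is an atom}\}$.
\end{theorem}

\subsection{Registers}\label{S registers}

Our algorithm keeps elements of the groups $G_V$ in \emph{$V$-registers}. A
register is never changed once it is created. For an atom $V$ it is a variable
of an SLP. Otherwise, a \emph{letter} for $V$ is one of the finitely many
generators of $G_V$ or a $W$-register with $W\in\cV_V$, or the inverse of
either. A word of letters labels a path in $X_V$. A $V$-register then holds,
in compressed form, a word that represents its value and labels a
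$\lambda$-quasi-geodesic, where $\lambda$ is a constant. We call this word its
\emph{chain}. The \emph{operations} are:
\begin{enumerate}[(O1)]
\item create a register for a generator of $G_V$, or for a product or an
inverse of $V$-registers;
\item turn a $W$-register into a $V$-register, where $W\in\Sigma_V$;
\item conjugate a $V$-register by $g\in G$, which gives a $gV$-register;
\item return the $j$-th letter of the chain of a register, if there is one;
\item test whether two $V$-registers have the same value.
\end{enumerate}
Only finitely many domains and conjugating elements will occur in the
algorithm.

Until Section~\ref{S finish} we fix a domain $U$ that is not an atom, and we
assume that the operations are available below the level of $U$. Let
$X=X_U$ and $Z=Z_U$. For an element or a word $w$, let $|w|$ be the distance
from $1$ to its image in $X$. A system is \emph{proper} if it is contained in
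$\Sigma_U\setminus\{U\}$. If $\Sigma$ is proper, so is
$\Sigma\cup\partial U$.

\subsection{Reduced elements}\label{S reduced}

We would like to split off the largest prefix of an element that lies in
$G_\Sigma$. We shall only do so up to boundary coordinates, in the following
sense.

\begin{definition}
An element $r\in G^*$ is \emph{$\Sigma$-reduced} if each
$V\in\Sigma^*\cap\Bg(r)$ lies in $\partial W$ for some $W\in\Bg(r)$.
\end{definition}

Such a $W$ is not an atom, so $W\notin\Sigma^*$. By (U1), it follows that
\begin{equation}\label{E standard}
\text{a $\Sigma$-reduced element $r$ with $\Bg(r)\subseteq\Sigma^*$ is
standard.}
\end{equation}

Fix a target $y\in G_U^*$, and let $u,p\in G_U^*$. We say that $p$ is
\emph{ahead of $u$ in $W$} if $u\not\sim_Wp$ and one of the following holds:
$p\sim_Wy$, or $W$ is not an atom and $p$ is at finite distance from a geodesic
$[u,y]$ in $\cC W$. This implies $W\in\Bg(u,y)$. We say that $u$ \emph{has
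passed} $p$ if each domain in which $p$ is ahead of $u$ lies in $\partial U$
or in $\partial W'$ for some $W'\in\Bg(u,y)$. In particular, all these domains
are atoms.

\begin{lemma}\label{L key}
Suppose that $u$ has passed $p$ and that $u\sim_Up$. Let $\Sigma$ be a proper
system and $\Pi=p\Sigma^*$. By (S2), choose $\hat y\in pG_\Sigma^*$ with
$\hat y\sim_Vy$ for $V\in\Pi$, and note that $\hat y\sim_Vp$ for
$V\notin\Pi$. If $\Pi\cap\Bg(u,y)\not\subseteq\partial U$, then
$\Bg(u,\hat y)\subseteq u\Theta^*$ for a proper system $\Theta$.
\end{lemma}

\begin{proof}
Put $A=(\Pi\cap\Bg(u,y))\setminus\partial U$ and $B=\Bg(u,p)\setminus\Pi$. Then
$A\ne\emptyset$ and $\Bg(u,\hat y)\subseteq A\cup B\cup\partial U$. If
$B\subseteq\partial U$, then $u\in pG^*_{\Sigma\cup\partial U}\,g$ for some
$g\in G_U$, and $\Theta=g^{-1}(\Sigma\cup\partial U)$ works. So assume
$B\not\subseteq\partial U$.

We claim that each $V\in A$ is orthogonal to each $W\in B$. Otherwise
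$\rho^V_W\sim_Wp$ by (\ref{E rho}). If $V\sqsubsetneq W$, then by (H2) $p$ is
ahead of $u$ in the non-atom $W$, which is impossible. So $V\pitchfork W$. By
(H1), $u\sim_V\rho^W_V$. Hence $y\not\sim_V\rho^W_V$, and (H1) gives
$y\sim_Wp$. So $p$ is ahead of $u$ in $W$. As $V\sqsubseteq U$, we have
$W\notin\partial U$. Therefore $W\in\partial W'$ with $W'\in\Bg(u,y)$.

Now $W'\notin\Pi$, because $W\notin\Pi$. So $W'$ is not nested in $V$. Since
$V\pitchfork W$, the domain $V$ is not nested in $W'$, and by (\ref{E protect})
it is not orthogonal to $W'$. Thus $V\pitchfork W'$, and
$\rho^V_{W'}\sim_{W'}p$. As $p$ is not ahead of $u$ in the non-atom $W'$, we
have $p\not\sim_{W'}y$. By (H1) and (H3),
\[
y\sim_V\rho^{W'}_V\sim_V\rho^W_V\sim_Vu .
\]
This contradicts $V\in A$ and proves the claim.

Define
\[
\bar B=\Sigma_U^*\cap\bigcap_{V\in A}V^\perp,\qquad
\bar A=\Sigma_U^*\cap\bigcap_{W\in\bar B}W^\perp .
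\]
Chains of systems have bounded length. So these are finite intersections, and
hence internal systems. Their generators are pairwise orthogonal or equal, so
$\Gamma=\bar A\cup\bar B$ is an internal system too. We have $A\subseteq\bar A$
and $B\cup\partial U\subseteq\bar B$. Both $A$ and $B$ contain a domain nested
in $U$, so $U\notin\Gamma$.

It remains to check the hypothesis of (U2). Let $M$ be a generator of $\Gamma$,
and let $\rho^M_W$ be defined. Then $W\notin\Gamma$. If $W\notin\Sigma_U^*$,
then $\rho^M_W\sim_W1\sim_Wu$ by (\ref{E rho}). Otherwise $W\notin\bar B$ shows
that $\rho^V_W$ is defined for some $V\in A$. We have $u\not\sim_V\hat y$ and
$u\sim_W\hat y$. So (H1) or (H2) gives $u\sim_W\rho^V_W$, and (H3) gives
$u\sim_W\rho^M_W$. \qed
\end{proof}

\subsection{Abstracting from the group $G_U$}\label{S abstract}

A family of groups $G_V\le\Lambda_V\le G_V^*$, for
$V\in\Sigma_U\setminus\{U\}$, is \emph{closed} if:
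\begin{itemize}
\item $\Lambda_W\le\Lambda_V$ for $W\in\Sigma_V$, and
$g\Lambda_Vg^{-1}=\Lambda_{gV}$ for $g\in G_U$;
\item for each $p\in\Lambda_V$ and each system $\Sigma$ there is
$q\in\Lambda_{\Sigma\cap\Sigma_V}$ such that $q^{-1}p$ is $\Sigma$-reduced.
\end{itemize}
Here $\Lambda_\Sigma$ is generated by the $\Lambda_W$, $W\in\Sigma$. Later,
$\Lambda_V$ will consist of the elements that can be computed with boundedly
many operations.

Fix a closed family. Let $\Lambda\le G_U^*$ be generated by $G_U$ and all
$\Lambda_V$. Let $\tL$ be the quotient of the free product of these groups by
the following \emph{elementary relations}:
\begin{itemize}
\item the identifications given by $G_V\le G_U$, $G_V\le\Lambda_V$ and
$\Lambda_W\le\Lambda_V$;
\item the conjugation maps $\Lambda_V\to\Lambda_{gV}$, for $g\in G_U$;
\item the commutation of $\Lambda_V$ with $\Lambda_W$, for $V\perp W$.
\end{itemize}
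The subgroups $\tL_\Sigma$ are defined like $\Lambda_\Sigma$. Geometric terms,
when applied to elements of $\tL$, refer to their images in $\Lambda$. We shall
see that the elementary relations imply all relations of $\Lambda$.

\begin{lemma}\label{L product}
Let $\Theta$ be a proper system and $s\in\tL_\Theta$.
\begin{enumerate}[(a)]
\item For each system $\Sigma$ there is $q\in\tL_{\Sigma\cap\Theta}$ such that
$q^{-1}s$ is $\Sigma$-reduced.
\item If $\Bg(s)=\emptyset$, then $s\in G_U$ holds in $\tL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_k$ generate $\Theta$, and let $\Delta$ be the system
$\bigcup_i\partial U_i$. Write $s=p_1\cdots p_k$ with $p_i\in\Lambda_{U_i}$.
For $j\ne i$, the element $p_j$ fixes each domain in $\Sigma_{U_i}^*$. A domain
outside $\Delta$ lies in at most one $\Sigma_{U_i}^*$. Hence
$\Bg(s)\subseteq\bigcup_i\Bg(p_i)$, and the two sides agree outside $\Delta$.

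For (a), write $p_i=q_ir_i$ with $q_i\in\Lambda_{\Sigma\cap\Sigma_{U_i}}$ and
$r_i$ $\Sigma$-reduced. The observation above, applied to $r_1\cdots r_k$,
shows that this product is $\Sigma$-reduced.

For (b), the observation gives $\Bg(p_i)\subseteq\Delta$. By closedness and
(\ref{E standard}), $p_i\in\Lambda_{\Delta\cap\Sigma_{U_i}}G_{U_i}$. So
$s=(\prod_{L\in\Delta}z_L)\,g$ with $z_L\in\Lambda_L$ and $g\in G_U$. Only
$z_L$ can move the coordinate $L$ by an infinite amount. So every $z_L$ is
standard. \qed
\end{proof}

\begin{proposition}\label{P closure}
For each $w\in\tL$ and each proper system $\Sigma$ there is $q\in\tL_\Sigma$
such that $q^{-1}w$ is $\Sigma$-reduced. Moreover, $\tL\to\Lambda$ is an
isomorphism.
\end{proposition}

\begin{proof}
The elements of $G_U$ have \emph{rank} $0$. An element has rank at most $m+1$
if it equals $sw'$, where $s\in\tL_\Theta$ for a proper system $\Theta$, and
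$w'$ is $\Theta$-reduced of rank at most $m$. Left multiplication by $g\in G_U$
preserves rank, since $gsw'=(gsg^{-1})(gw')$.

\medskip\noindent
{\bf Claim:} If $w$ has rank at most $m$, then there is $q\in\tL_\Sigma$ such
that $q^{-1}w$ is $\Sigma$-reduced of rank at most $m$.

\medskip\noindent
{\it Proof of the claim.}
The case $m=0$ is trivial. Let $w=sw'$ as above, with $w'$ of rank at most
$m-1$, and take the image $y$ of $w$ as the target. If $1$ is ahead of $s$ in
$W$, then $W\in\Theta^*\cap\Bg(s,y)$. Since $w'$ is $\Theta$-reduced, $s$ has
passed $1$. Choose $\hat y\in G_\Sigma^*$ as in Lemma~\ref{L key}. Then
\[
\Bg(s,\hat y)\subseteq\Gamma:=s\Psi^*\quad\text{for some proper system }\Psi .
\]
This follows from the lemma unless $\Sigma^*\cap\Bg(s,y)\subseteq\partial U$.
In that case $\Psi=\Theta\cup\partial U$ works.

By induction, $w'=q'w''$ with $q'\in\tL_\Psi$ and $w''$ $\Psi$-reduced of rank
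at most $m-1$. By Lemma~\ref{L product}(a), $s=q_1s_1$ with
$q_1\in\tL_{\Sigma\cap\Theta}$ and $s_1$ $\Sigma$-reduced.

We have $\Bg(q_1,s)\subseteq\Gamma$. Indeed, $q_1\sim_W1\sim_W\hat y$ for
$W\notin\Sigma^*$. So the domains of $\Bg(q_1,s)$ outside $\Sigma^*$ lie in
$\Gamma$. The others lie in the boundaries of these, and hence in $\Gamma$ too.

Thus $\Bg(s_1^{-1})\subseteq\Psi^*$. Lemma~\ref{L product} and
(\ref{E standard}) give $s_1=hq_2$ with $h\in G_U$ and $q_2\in\tL_\Psi$. Put
$s_2=hq_2q'h^{-1}\in\tL_{h\Psi}$. Write $s_2=q_3s_3$ with
$q_3\in\tL_{\Sigma\cap h\Psi}$ and $s_3$ $\Sigma$-reduced. Then
\[
w=q\cdot s_3\cdot hw'',\qquad\text{where }q=q_1q_3\in\tL_\Sigma .
\]
Here $s_3\in\tL_{h\Psi}$, and $hw''$ is $h\Psi$-reduced of rank at most $m-1$.
So $q^{-1}w$ has rank at most $m$.

It remains to see that $q^{-1}w$ is $\Sigma$-reduced. Put $b=qs_3$. Then
$\Gamma=bh\Psi^*$, and $\Gamma$ contains $\Bg(s,q)$ and $\Bg(q,b)$. Let
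$V\in\Sigma^*\cap\Bg(q,y)$. Then $V\in\Bg(q,\hat y)\subseteq\Gamma$, and there
are two cases.
\begin{itemize}
\item $V\in\Bg(q,b)$. Then $V\in\partial W$ with
$W\in\Bg(q,b)\subseteq\Gamma$. As $W$ is not an atom and $hw''$ is
$h\Psi$-reduced, $b\sim_Wy$.
\item $V\in\Bg(b,y)$. Then $V\in\partial W$ with $W\in\Bg(b,y)\setminus\Gamma$,
so $q\sim_Wb$.
\end{itemize}
In both cases $W\in\Bg(q,y)$. This proves the claim.

\medskip
The claim for $\Sigma=\Sigma_V$ shows that left multiplication by $\Lambda_V$
raises the rank by at most one. So every element has finite rank, and the first
assertion follows.

For the second, we show by induction on the rank that $\Bg(w)=\emptyset$
implies $w\in G_U$. If $w=sw'$ as above, then $\Bg(w')\subseteq\Theta^*$. So
$\Bg(w')=\emptyset$ by (\ref{E standard}), and $w'\in G_U$ by induction. Now
$s\in G_U$ by Lemma~\ref{L product}(b). Since $G_U$ embeds in $\Lambda$, the
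kernel is trivial. \qed
\end{proof}

\subsection{Finding short words}\label{S short}

A \emph{letter} of $\Lambda$ is a generator of $G_U$, its inverse, or an
element of some $\Lambda_V$ with $V\in\cV_U$. We show that these letters
suffice to write uniform quasi-geodesics. For this we need a uniform version
of reducedness.

\begin{lemma}\label{L uniform}
For each system $\Sigma$ there is a constant $K$, independent of the
ultrapower, with the following property. If $r$ is $\Sigma$-reduced, then there
is $h\in G_\Sigma$ such that each $V\in\Sigma^*$ with $d_V(1,hr)>K$ lies in
$\partial W$ for some $W\in\Bg(hr)$.
\end{lemma}

\begin{proof}
In this proof, ``close'' refers to constants that depend only on $\Sigma$.
Choose $g\in G_\Sigma^*$ close to $r$ in all domains of $\Sigma^*$. Then
$\Bg(g)=\Sigma^*\cap\Bg(r)$. Let $L\in\Bg(g)$, say $L\in\partial W$ with
$W\in\Bg(r)\setminus\Sigma^*$.

We show that $g$ is close to $\rho^L_V$ whenever this is defined. For
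$V\notin\Sigma^*$ both are close to $1$. For $V\in\Sigma^*$ we have
$V\pitchfork W$, as in the proof of Lemma~\ref{L key}. By (\ref{E rho}),
$r\not\sim_W\rho^V_W$. So $r$ is close to $\rho^W_V$, which is close to
$\rho^L_V$ by (H3).

Two atoms $L,L'\in\Bg(g)$ cannot be transverse, since (H1) would then fail for
the point $1$. So by (S4), $\Delta=g^{-1}\Bg(g)=\Bg(g^{-1})$ is a system from a
finite list that depends only on $\Sigma$. By (U1), $g^{-1}=zh$ with
$z\in G_\Delta^*$ and $h\in G_\Sigma$. The point $h^{-1}=gz$ is close to $g$,
and hence to $r$, in all domains of $\Sigma^*\setminus\Bg(g)$. Translating by
$h$ gives the lemma. \qed
\end{proof}

\begin{proposition}\label{P short}
There is a constant $C$, independent of the ultrapower and the closed family,
such that each $y\in\Lambda$ with $|y|$ finite is a product of at most
$C|y|+C$ letters of $\Lambda$.
\end{proposition}

\begin{proof}
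We first show that each $y\in\Lambda$, with $|y|$ finite or not, satisfies:
\begin{quote}
$(\dagger)$\quad $y$ is a finite product of letters, or some finite product $m$
of letters has $d_U(m,y)\le d_U(1,y)-1$.
\end{quote}
This is trivial for $\Lambda$ itself. We prove it in a form that passes to
ultraproducts. So let $\Lambda\le G_U^*$ be any group that contains $G_U$ and
a family $(\Lambda_V)$ with the first property of closed families. Assume that
for all $w\in\Lambda$ and proper $\Sigma$, some $q\in\Lambda_\Sigma$ makes
$q^{-1}w$ $\Sigma$-reduced.

Let $1=p_0,\dots,p_k$ be a finite sequence in $G_U^*$ in which each
$p_i^{-1}p_{i+1}$ is standard or lies in some $G_V^*$, $V\in\cV_U$. We
construct finite products $u_i$ of letters such that $u_i$ has passed $p_i$.
Let $u_0=1$. For a standard step let $u_{i+1}=u_i$. Otherwise put
$\Pi=p_i\Sigma_V^*$. If $\Pi\cap\Bg(u_i,y)\subseteq\partial U$, then again
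$u_{i+1}=u_i$ works. If not, Lemma~\ref{L key} provides $\hat y$ and $\Theta$.
Choose $u_{i+1}\in u_i\Lambda_\Theta$ such that $u_{i+1}^{-1}y$ is
$\Theta$-reduced. In a domain outside $u_i\Theta^*$, the point $u_{i+1}$ is at
finite distance from $\hat y$, and hence from $y$ or from $p_{i+1}$. So
$p_{i+1}$ can be ahead of $u_{i+1}$ only in domains of
$u_i\Theta^*\cap\Bg(u_{i+1},y)$. By reducedness, $u_{i+1}$ has passed
$p_{i+1}$. Write $u=u_k$ and $p=p_k$.

If $|y|$ is finite, we can take $p=y$. Then $\Bg(u,y)$ consists of atoms, and
therefore lies in $\partial U$. By our assumption and (\ref{E standard}),
$u^{-1}y\in\Lambda_{\partial U}G_U$. So $y$ is a finite product of letters.

If $|y|$ is infinite, we can use (S5) to choose $p$ with
$d_U(p,y)\le d_U(1,y)-2c$, for a large constant $c$. Let
$W\in\Bg(u,y)$ with $W\sqsubsetneq U$. Since $u$ has passed $p$, either
$W\in\Bg(p,y)$, or $W\in\partial W'$ with $W'\in\Bg(p,y)$ and
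$W'\sqsubsetneq U$. By (H2) and (H3), $\rho^W_U$ is within $2E$ of a geodesic
$[p,y]$ in $\cC U$.

If $d_U(u,y)\le d_U(p,y)+c$, put $m=u$. Otherwise let $m$ be the first point
with $d_U(m,y)\le d_U(p,y)+c$ on a hierarchy path from $u$ to $y$. By (S2) we
may assume that $m\in G_U^*$ and $m\sim_Lu$ for $L\in\partial U$. This changes
the other coordinates by a uniformly bounded amount. Now $m\sim_Uu$. So any
$W\in\Bg(u,m)$ is properly nested in $U$, and it lies in $\Bg(u,y)$ by (H5).
Then $\rho^W_U$ is within $2E$ of both $[u,m]$ and $[p,y]$, which is impossible
for large $c$. Hence $u^{-1}m$ is standard, and $m$ satisfies $(\dagger)$.

Next, the number of letters in $(\dagger)$ has a bound $C_0$ that is valid for
all closed families. Otherwise choose a counterexample for each $C_0=1,2,\dots$
and take a non-principal ultraproduct. An ultraproduct of ultrapowers of $G$ is
an ultrapower of $G$. By Proposition~\ref{P closure} and
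Lemma~\ref{L uniform}, the ultraproduct of the groups $\Lambda$ satisfies the
assumption above. So $(\dagger)$ holds there with some finite number of
letters, which contradicts {\L}o\'s's theorem.

Applying $(\dagger)$ repeatedly writes $y$ with at most $C_0(d_U(1,y)+1)$
letters. By (S5), this proves the proposition. \qed
\end{proof}

\subsection{Words with boundedly many letters}\label{S bounded}

We return to registers.

\begin{proposition}\label{P bounded}
For each $m$ there is an algorithm that takes a word $w$ of at most $m$ letters
for $U$, performs a bounded number of operations of lower level, and
\begin{enumerate}[(a)]
\item returns a word of length at most $\min\{m,C|w|+C\}$ that equals $w$ in
$G_U$;
\item decides whether $w=1$ in $G_U$;
\item decides whether $w\in Z$, and if so writes $w$ as a product of
$L$-registers, $L\in\partial U$.
\end{enumerate}
\end{proposition}

\begin{proof}
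Fix enumerations of $\Sigma_U\setminus\{U\}$ and of $G_U$. The \emph{search of
depth $t$} starts with the registers in $w$ and runs $t$ rounds. Round $i$
applies (O1)--(O4) in all possible ways to the registers obtained so far, using
the first $i$ domains, the first $i$ conjugating elements and the positions
$j\le i$.

The search then tries all derivations of size at most $t$ that start from $w$,
use elementary relations, and involve only the registers obtained and the first
$t$ elements of $G_U$. Each step is checked by lower level operations, or in a
fixed finite part of the multiplication table of $G_U$. For (a), return a
shortest word of letters that is reached. For (b) and (c), answer yes if the
empty word, respectively a product of the required form, is reached. All
equalities found are true, and the number of operations is bounded in terms of
$m$ and $t$.

Suppose that for each $t$ the search of depth $t$ fails on some input $w_t$.
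Take a non-principal ultrafilter on the indices $t$. Let
$\Lambda_V\le G_V^*$ consist of the classes of those sequences whose $t$-th
term is, for almost all $t$, the value of a $V$-register obtained within a fixed
number of rounds in the $t$-th search.

We show that this family is closed. The first property follows from
(O1)--(O3). We prove the second by induction on the level of $V$. Let
$p\in\Lambda_V$. If $V\in\Sigma$, take $q=p$. If $V\notin\Sigma$ is an atom,
take $q=1$. Otherwise replace $\Sigma$ by $\Sigma\cap\Sigma_V$. By induction,
Proposition~\ref{P closure} holds with $V$ in place of $U$. By (O4), it applies
to each finite prefix of the chain of $p$. This settles the case of a finite
chain.

If the chain is infinite, then $V\in\Bg(p)$, because chains are
$\lambda$-quasi-geodesics. Let $p'$ be a long finite prefix, and choose
$q\in\Lambda_\Sigma$ such that $q^{-1}p'$ is $\Sigma$-reduced. Let
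$W\in\Sigma^*\cap\Bg(q,p)$. If $W\in\partial V$, there is nothing to prove.
Otherwise $\rho^W_V$ is within $K_\Sigma$ of $1$, and hence far from the
geodesic $[p',p]$ in $\cC V$. By (H2), $W\in\Bg(q,p')$. So $W\in\partial W'$
with $W'\in\Bg(q,p')$ and $W'\sqsubsetneq V$. By (H3), $\rho^{W'}_V$ is also
far from $[p',p]$, and so $W'\in\Bg(q,p)$. Thus $q^{-1}p$ is $\Sigma$-reduced.

The words $w_t$ define a word $w$ of at most $m$ letters of $\Lambda$. By
Proposition~\ref{P short}, it equals a word of length at most $C|w|+C$. If
$w\in Z^*$, then $w\in\Lambda_{\partial U}$, by Proposition~\ref{P closure} and
(\ref{E standard}). Since $\tL=\Lambda$, these equalities have finite
derivations, and so has $w=1$ if it is true. A finite derivation is valid for
almost all $t$, and it is tried for large $t$. So the search succeeds for
almost all $t$, a contradiction. \qed
\end{proof}

\begin{corollary}\label{C explicit}
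There is a constant $\kappa$ such that a word $w$ of any length can be
rewritten as a $\kappa$-quasi-geodesic word, and tasks (b) and (c) can be
solved for it, in polynomial time with polynomially many lower level
operations.
\end{corollary}

\begin{proof}
Take $k$ and $\kappa$ for $C$ from Section~\ref{S hyp}. Apply (a) to all
factors of length at most $k$, replace a factor whenever it gets shorter, and
repeat until no factor does. The result is a $\kappa$-quasi-geodesic. If it
lies in $Z$, then it has at most $\kappa$ letters, so (b) and (c) apply. \qed
\end{proof}

\subsection{Cancelling compressed quasi-geodesics}\label{S cancel}

For a word $P$, let $P_i$ be the vertex of $X$ represented by $P[:i]$.

\begin{lemma}\label{L cancel}
Fix $\lambda$. Let $P,Q$ be $\lambda$-quasi-geodesic words, given by SLPs of
size at most $s\ge2$. Let $\gamma$ be the Gromov product of their endpoints at
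$1$. In polynomial time, with polynomially many lower level operations, one can
compute positions $i,j$ and a word $c$ of bounded length such that
\[
P[:i]\,c=Q[:j]\ \text{ in }G_U\qquad\text{and}\qquad|P_i|=\gamma+O(\log s).
\]
\end{lemma}

\begin{proof}
Any such identity implies $|P_i|\le\gamma+O(1)$. So we only need the lower
bound. We keep a table of the elements of $G_U/Z$ met during the computation,
and use Corollary~\ref{C explicit} to avoid duplicates. Each element $g$ gets a
number and a fixed $\kappa$-quasi-geodesic word $\underline g$. Put
$\|g\|=\len(\underline g)$, so that $|g|\le\|g\|\le\kappa|g|+\kappa$.

Let $r=r_0\lceil\log s\rceil$, where the constant $r_0$ is chosen last. Call a
vertex of $P$ or $Q$ \emph{safe} if its distance from $1$ lies between $Dr$ and
$\gamma-Dr$, for a large constant $D$. A safe vertex is within a constant $a$
of the other path. Fix $i_0=O(r)$ so large that a prefix of $P$ of length
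$i_0$ ends at distance at least $2Dr$ from $1$. If some initial step below
fails, then $\gamma=O(r)$, and we return $i=j=0$.

\medskip\noindent
{\it Windows and links.}
A \emph{window} is a factor of $P$ or $Q$ of length $2r$. There are $M=O(rs)$
windows. We regard a window $W$ as a path with midpoint $1$ and endpoints
$W^-,W^+$. Let $W^P_i$ and $W^Q_j$ be the windows centered at positions $i$ of
$P$ and $j$ of $Q$.

A \emph{slide} is a triple $(W,W',g)$ such that $W$ and $W'$ are the prefix
and the suffix of a factor of length $2r+1$, and $g$ is the middle letter of
that factor. A \emph{match} is a triple $(W,W',g)$ with $\|g\|\le b$ and the
following property. For each of the two vertices $v$ of $W$ that are
$\lfloor r/2\lambda\rfloor$ steps from the midpoint, the corresponding half of
$W'$ has a vertex $v'$ with $\|v^{-1}gv'\|\le b$.

Any two pairs $(i,j)$ in the safe part with $d(P_i,Q_j)\le a$ are connected by
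changing one index at a time by one, through pairs at uniformly bounded
distance. We choose the constant $b$ so that all these pairs give matches
$(W^P_i,W^Q_j,P_i^{-1}Q_j)$.

Hyperbolicity and acylindricity give the following fact.
\begin{quote}
$(\ddagger)$\quad There is $a_1$, and for each $b'$ there are $R,N$, with the
following property. For any windows $W_0,W$, at most $N$ elements $g$ satisfy
$|g|\le b'$ and $(W_0^\pm|gW^\pm)_1\ge R$ for both signs. For each such $g$,
the path $gW$ passes within $a_1$ of $1$.
\end{quote}
Indeed, for two such elements $g,g'$, the paths $gW$ and $g'W$ both follow
$W_0$. So $g'g^{-1}$ moves two far apart vertices of $gW$ by at most
$2b'+O(1)$. The second assertion holds because
$(gW^-|gW^+)_1\le(W_0^-|W_0^+)_1+2\delta$.

A slide or a match $(W,W',g)$ satisfies $(W^\pm|gW'^\pm)_1\ge\varepsilon r$,
for a constant $\varepsilon>0$ and large $r_0$. So there are $O(M^2)$ matches.
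Start with the matches $(W^P_{i_0},W^Q_j,P_{i_0}^{-1}Q_j)$ with $j=O(r)$.
Repeatedly replace one of the two windows along a slide, in either direction,
and adjust $g$. Keep the result if it is a match. This search takes polynomial
time and finds the matches of all safe pairs with $d(P_i,Q_j)\le a$. A
\emph{link} is a slide, a match found in this way, or the inverse
$(W',W,g^{-1})$ of either.

\medskip\noindent
{\it Cylinders.}
Let $b_0=\kappa(a+a_1)+\kappa$, and let $b_1$ be a constant that is large
compared with $b_0$. Let $(O(W))_W$ be the smallest family of subsets of $G_U/Z$
such that $1\in O(W)$ for all $W$, and
\[
o\in O(W),\quad(W,W',g)\text{ a link},\quad\|g^{-1}o\|\le b_1
\quad\Longrightarrow\quad g^{-1}o\in O(W').
\]
Take $R,N$ from $(\ddagger)$ for $b'=b_1$. Suppose that $(W,o)$ is derived from
$(W_0,1)$ in $k\le NM$ steps. The ends of successive paths $o^{-1}W$ have
Gromov product at least $\varepsilon r-b_1$ at $1$. Hence
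\[
(W_0^\pm|o^{-1}W^\pm)_1\ \ge\ \varepsilon r-b_1-\delta\lceil\log_2NM\rceil\
\ge\ R
\]
if $r_0$ is large. By $(\ddagger)$, at most $NM$ pairs are derived from
$(W_0,1)$ within $NM$ steps. So no pair needs $NM$ steps, and these are all the
pairs derived from $(W_0,1)$. It follows that the family is computable in
polynomial time, and that each $o\in O(W)$ is within $a_1$ of the path $W$.

Define
\[
\Cyl(P)=\{P_i\,o\mid o\in O(W^P_i),\ \|o\|\le b_0\},
\]
and define $\Cyl(Q)$ in the same way. \emph{These two sets coincide along the
safe part}, apart from a bounded margin at its ends. To see this, let
$x=P_i\,o\in\Cyl(P)$. Slide along $P$ to a vertex within $a_1$ of $x$. The
number of slides is bounded in terms of $b_0$, so all of them respect the bound
$b_1$. Then cross by a match to a vertex $Q_j$ within $a+a_1$ of $x$. We obtain
$Q_j^{-1}x\in O(W^Q_j)$ and $\|Q_j^{-1}x\|\le b_0$. So $x\in\Cyl(Q)$. The
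converse is symmetric.

\medskip\noindent
{\it The transducer.}
Choose constants $b_3\gg b_2\gg b_0$. For $x\in\Cyl(P)$, consider the points
$x'\in\Cyl(P)$ with $b_2<\|x^{-1}x'\|\le b_3$ and $|x'|>|x|$. Away from the end
of $P$ there are such points, since $\Cyl(P)$ contains the vertices of $P$. The
\emph{successor} of $x$ is the one for which $x^{-1}x'$ has the least number in
the table. This rule refers only to the set $\Cyl(P)$. So along the safe part,
$P$ and $Q$ give the same successors.

If $x=P_i\,o$ and $x'=P_{i'}o'$ are at such a distance, then $|i'-i|$ is
bounded, and $|x'|>|x|$ is equivalent to $i'>i$. So the successor can be
determined from $o$ and the factor of length $2r+O(1)$ around position $i$.
Hence a deterministic transducer with polynomially many states follows the
successors and outputs the numbers of the elements $f=x^{-1}x'$. For each of
its transitions we also compute the element $z\in Z$ with
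\[
P[i+1:i']\,\underline{o'}=\underline o\,\underline f\,z\quad\text{in }G_U .
\]

Run the transducer on $P$ and on $Q$ from the same point $P_{i_0}$. Its
position in $\Cyl(Q)$ is found among the first $O(r)$ indices. Compute the
longest common prefix of the two outputs. By binary search, find the positions
$i,j$ and the elements $o,o'$ at which the two runs have produced this prefix.
Then $P_i\,o=Q_j\,o'$ in $G_U/Z$, and $|P_i|\ge\gamma-O(r)$.

Finally, we multiply the central elements $z$ along both runs. Their sequences
are given by SLPs, so this takes polynomially many operations on
$L$-registers, $L\in\partial U$. Together with the central discrepancy at the
starting point, this gives $z'\in Z$ such that
$c=\underline o\,\underline{o'}^{\,-1}z'$ satisfies $P[:i]\,c=Q[:j]$ in $G_U$.
\qed
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{T main}}\label{S finish}

The SLPs produced by the transducer are discarded once $i$, $j$ and $c$ are
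known. This keeps the stored chains small.

\begin{lemma}\label{L multiply}
There is a constant $\lambda$ with the following property. Let $n$ be given.
Then any sequence of at most $n$ requests, each for a letter or for a product
or an inverse of earlier results, can be answered one at a time with compressed
$\lambda$-quasi-geodesic words. The total time and the number of lower level
operations are polynomial in $n$.
\end{lemma}

\begin{proof}
Let $\mu$ be a Morse constant for $\kappa$-quasi-geodesics, and put
$c_0=2\mu+\delta$. Take $\ell_0,\lambda$ for $\kappa,c_0$ from
Section~\ref{S hyp}, and then a large constant $\ell\ge\ell_0$. The answer to
request $t$ is a word, divided by markers into $\kappa$-quasi-geodesic pieces,
such that:
\begin{itemize}
\item $(u|v)_x\le c_0$ whenever $u,v$ lie on consecutive pieces that meet at
$x$;
\item all pieces but the first and last have length at least $\ell(n-t+1)$.
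\end{itemize}
It is then a $\lambda$-quasi-geodesic. All answers and their inverses are
stored in one composition system. Only products need an argument.

Let $A,B$ be earlier answers. Apply Lemma~\ref{L cancel} to $P=A^{-1}$ and
$Q=B$. We get $AB=A'cB'$ in $G_U$, where $A'$ is a prefix of $A$ and $B'$ is a
suffix of $B$. The endpoint $e$ of $A'$ is within $O(\log s)$ of the center of
the triangle with sides $A$ and $B$. So $(x|y)_e=O(\log s)$ for $x$ on $A'$ and
$y$ on $B'$.

Let $H$ be a large constant multiple of $\ell n+\log s$. If $\len(A')\le3H$,
let $x$ be the start of $A'$. Otherwise choose $x$ between $H$ and $2H$ letters
before $e$, such that its own piece has at least $\ell(n-t+1)$ letters before
$x$ and at least $\ell$ letters after $x$. This is possible because the old
inner pieces have length at least $\ell(n-t+2)$. Choose $y$ on $B'$
symmetrically. The word from $x$ to $y$ has length $O(H)$. Replace it by a
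single $\kappa$-quasi-geodesic piece, using Corollary~\ref{C explicit}.

If the new piece is an inner piece, then it is long enough, since
$d(x,y)\ge H/\lambda-O(\log s)$. Suppose that $x$ is not the start of $A'$. Let
$u$ lie on the piece before $x$, and let $x'$ be the vertex of $A'$ that is
$\ell$ letters after $x$. Then $(u|x')_x\le\mu$. Both $(x'|e)_x$ and $(e|y)_x$
are large, by the choice of $\ell$ and $H$. So $(x'|y)_x>\mu+\delta$, and
therefore $(u|y)_x\le\mu+\delta$. This gives $(u|v)_x\le c_0$ for each $v$ on
the new piece. The same argument applies at $y$, and the conditions at the old
markers persist.

The new productions consist of two factors of old variables and $O(H)$
letters, together with their inverses. So a request increases the size $\sigma$
of the composition system by $O(n+\log\sigma)$. Hence $\sigma$ stays polynomial
in $n$. \qed
\end{proof}

\noindent
{\em Proof of Theorem~\ref{T main}.}
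We implement the registers by induction on the level. It suffices to do so for
one domain $U$ in each orbit, and to identify the other groups in that orbit
with $G_U$ by fixed conjugations.

For an atom, (O1) adds a production to an SLP, and (O5) is an oracle query.
Now let $U$ be a non-atom. Operation (O1) is Lemma~\ref{L multiply}. So is
(O2), since an element of $G_W$, $W\in\Sigma_U\setminus\{U\}$, is a fixed
conjugate of a letter. Operation (O4) reads a letter of a compressed word. For
(O5), compute a chain for $p^{-1}q$. If it has more than $\lambda$ letters,
then $p\ne q$. Otherwise use Proposition~\ref{P bounded}(b).

Operation (O3) amounts to applying an automorphism of $G_U$ induced by
$\Stab(U)$. By (S4), these automorphisms fall into finitely many outer classes.
Choose representatives $\alpha_1=\mathrm{id},\alpha_2,\dots,\alpha_k$. With
each value $p$ we store all the $\alpha_i(p)$. Products and inverses are
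computed componentwise. Operation (O3) permutes the components and conjugates
them by fixed elements. In (O2), each component is obtained from a lower level
conjugation. So each operation causes only a constant number of requests.

An operation calls only operations of lower level. If there are at most $n$
operations above some level, then there are at most polynomially many in $n$ at
that level. The number of levels is bounded. So bounds for all levels can be
fixed in advance, as Lemma~\ref{L multiply} requires, and they are polynomial
in the number of operations at the top. Given an SLP over the generators of
$G=G_S$, we create an $S$-register for each variable, and compare the register
of the start variable with $1$. \qed

\section{Applications}

We first recover the situation of \cite{HL}. Let $G$ be a non-elementary group
that is hyperbolic relative to finitely many infinite, finitely generated,
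proper subgroups. It is a relative HHG whose domains are $S$ and the peripheral
cosets \cite[Section~9]{BHS2}. Take the cosets as atoms, with their stabilizers
as supports. There is no orthogonality, and all boundaries are empty.
Conditions (S1)--(S4) follow from the standard properties of projections to
peripheral cosets, and (S5) is the acylindricity of the relative Cayley graph
\cite{Osin}. So $\CWP(G)$ reduces to the peripheral subgroups. This applies to
HNN-extensions and amalgamated products over finite subgroups, which are
hyperbolic relative to their vertex groups.

Next we consider the \emph{short HHGs} of Mangioni \cite{Man}.

\begin{theorem}\label{T short}
$\CWP(G)\in\mathsf P$ for every acylindrically hyperbolic short HHG $G$.
\end{theorem}

\begin{proof}
We recall the structure from \cite{Man}. The group acts cocompactly on a graph
without triangles and squares. The stabilizer of a vertex $v$ has an
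equivariantly chosen cyclic normal subgroup $Z_v$. This subgroup fixes the
neighbours of $v$, and $\Stab(v)/Z_v$ is hyperbolic. Apart from $S$, the
unbounded domains have the form $\ell_v$ or $U_v$. We have $\ell_v\perp U_v$,
and $\ell_w\sqsubseteq U_v$ for each neighbour $w$ of $v$. There are no other
nesting or orthogonality relations among them than these and their
consequences. The domain $\ell_v$ is unbounded exactly if $Z_v$ is infinite.
In that case $Z_v$ acts geometrically on the quasi-line $\cC\ell_v$, and with
uniformly bounded orbits on the neighbouring quasi-lines. The domain $U_v$ is
unbounded if two neighbouring quasi-lines are. Finally, $\Stab(v)$ acts
geometrically on the product region of $\ell_v$. The domain $S$ is unbounded
because $G$ is acylindrically hyperbolic.

Take the unbounded $\ell_v$ as atoms, with $G_{\ell_v}=Z_v$. Let $G_{U_v}$ be
$\Stab(v)$ if $Z_v$ is finite, and the centralizer of $Z_v$ in $\Stab(v)$
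otherwise. Put $\partial U_v=\{\ell_v\}\cap\dU$.

Infinite groups $Z_v,Z_w$ at adjacent vertices normalize each other and
intersect trivially, so they commute. This gives (S1). Conditions (S2) and (S4)
follow from the geometric actions. For (S3), the set $U_v^\perp$ is
$\partial U_v$. The set $\ell_v^\perp$ is $\Sigma_{U_v}$ if $U_v$ is unbounded,
and has at most one element otherwise. There are no triangles or squares. So
for $v\ne w$, the set $\Sigma_{U_v}\cap\Sigma_{U_w}$ is contained in
$\{\ell_v,\ell_w\}$ if $v,w$ are adjacent, and has at most one element if they
are not. All other systems, apart from $\Sigma_S$, are sets of orthogonal
atoms. So (S3) holds.

The quasi-isometries in (S5) come from the description of the top space of an
HHG as the space obtained by coning off all proper domains
\cite[Section~2]{BHS3}. For $S$, acylindricity is \cite[Section~14]{BHS1}. For
$U_v$, the graph in (S5) is a hyperbolic group coned off along finitely many
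cyclic subgroups, and acylindricity follows from \cite{Osin}. All atoms have
cyclic groups, so Theorem~\ref{T main} applies. \qed
\end{proof}

An Artin group has \emph{large and hyperbolic type} if all labels of its
defining graph are at least $3$ and no triangle has three labels equal to $3$.
This includes \emph{extra-large type}, where all labels are at least $4$.

\begin{corollary}\label{C short}
The compressed word problem is in $\mathsf P$ for Artin groups of large and
hyperbolic type, for surface group extensions of lattice Veech groups, and for
fundamental groups of non-geometric graph manifolds.
\end{corollary}

\begin{proof}
For Artin groups, \cite{LS} reduces us to a connected defining graph. With at
most two vertices, the group is virtually a direct product of $\mathbb Z$ and a
free group, and the result is known \cite{Lbook}. The remaining groups are
acylindrically hyperbolic. They are HHGs by \cite{HMS,DDLS,HRSS}, and these
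structures are short \cite{Man}. \qed
\end{proof}

Short HHGs have at most three levels. Mapping class groups have arbitrarily
many.

\begin{corollary}\label{C mcg}
The compressed word problem is in $\mathsf P$ for the mapping class group of
every orientable surface of finite type, and for every braid group.
\end{corollary}

\begin{proof}
We may assume that the group is infinite. Take the usual HHG structure
\cite{MM2,BHS2}. The domains in $\dU$ are the connected essential subsurfaces
other than pairs of pants. Let the annuli be the atoms. Let $G_U$ consist of
the mapping classes supported in $U$, with $G_S=G$. For a non-annular $U$, let
$\partial U$ consist of its boundary annuli.

Condition (S1) is clear. Condition (S2) and the first part of (S4) follow from
the description of the stabilizer of a multicurve as a product of marking
graphs \cite{BM}. The second part of (S4) holds because $G_U$ induces a
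subgroup of finite index in the mapping class group of the interior of $U$. A
system is the set of domains that can be isotoped into a fixed, possibly
disconnected, essential subsurface. Such subsurfaces have complements and
essential intersections, which gives (S3). The quasi-isometry in (S5) is from
\cite{MM1}, and acylindricity is Bowditch's theorem \cite{Bow}. For Farey
graphs it also follows from \cite{Osin}.

Finally, braid groups embed in mapping class groups of closed surfaces, and the
compressed word problem of a finitely generated subgroup reduces to that of the
ambient group. \qed
\end{proof}

If a group from Corollary~\ref{C short} or~\ref{C mcg} contains a free group of
rank two, then its compressed word problem is $\mathsf P$-complete, by
\cite{Loh}. By \cite{Schl}, all finitely generated subgroups of its
automorphism group have word problem in $\mathsf P$.

\section{Open Problems}\label{S open}

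Our proof uses that the supports of orthogonal domains commute. It says nothing
about HHGs whose product regions do not split algebraically, such as
irreducible lattices in products of trees. It would be useful to verify
Definition~\ref{D supports} for further Artin groups and for quotients of
mapping class groups by powers of Dehn twists.

The group is fixed throughout. The degree of the polynomial grows with the
number of levels, and the search depth in Proposition~\ref{P bounded} is not
explicit. One may ask for explicit bounds.

The groups $\Aut(F_n)$ with $n\ge3$ are not hierarchically hyperbolic, and we
have not been able to extend the method to them. Is their compressed word
problem in $\mathsf P$?

\end{document}
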